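\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,tikz}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sym}{\mathcal{S}_0}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Eb}{\overline{E}_L}
\newcommand{\sigd}{\sigma_{\mathrm{1D}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Bounded Surface Tension for the Isotropic-Nematic Interface in Landau-de Gennes with Large Elastic Anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

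\begin{document}
\maketitle

\begin{abstract}
We determine the order of magnitude of the isotropic-nematic surface tension in the Landau-de Gennes model for all positive values of the elastic ratio $L=L_2/L_1$.
The one-dimensional theory of de Gennes, recently confirmed for $L<0$, predicts that the tension grows like $\sqrt L$.
We show that the energy $\Gamma$-converges to $\sigma(L)$ times the perimeter, and that $\sigma(L)$ lies between two positive constants independent of $L$.
For large $L$ the prediction therefore fails, and so does the reduction to one dimension.
The proof constructs an exactly divergence-free transition layer made of branching twist walls.
We also show that, for large $L$, there are entire minimizers containing both phases and none of them is one-dimensional.

\medskip
\noindent\textbf{Keywords:} Isotropic-nematic interface, surface tension, singular limit, branching, one-dimensional symmetry, Landau-de Gennes energy.
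\end{abstract}

\section{Introduction}

This article concerns the interface between the isotropic and nematic phases of a liquid crystal at their coexistence temperature.
In 1971, de Gennes \cite{dG} computed its tension in a model with two elastic constants $L_1,L_2$, assuming that the order parameter is uniaxial and depends only on the normal variable.
He found a tension proportional to $\sqrt{L_1+\frac23L_2}$ for a director normal to the interface, and to $\sqrt{L_1+\frac16L_2}$ for a tangential director.
This predicts normal anchoring if $L_2<0$ and tangential anchoring if $L_2>0$.

Much of the later work drops uniaxiality and keeps the one-dimensional ansatz.
Biaxial profiles were computed in \cite{KBAM,PSW}, and the stability of one-dimensional profiles is analyzed in \cite{CZZ,PWZZ,WW}.
Questions of one-dimensional symmetry in the spirit of De Giorgi were raised in \cite{PWZZ}, and answered for $L_2=0$ under an additional assumption in \cite{CZZ}.

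In three dimensions, the case $L_2=0$ falls under the theory of Lin, Pan and Wang \cite{LPW}.
For $L_2<0$, Lin, Wang and Zhang \cite{LWZ} recently proved that de Gennes' value is exact; see \cite{DRW} for the dynamics.
Their argument uses the sign of $L_2$.
For $L_2>0$ there are formal asymptotics \cite{FWZZ} and rigorous results for simpler vector models \cite{GNSV,LW}.
To our knowledge, it has remained open whether the one-dimensional theory gives the correct tension, or even its order of magnitude, in the tensor model with $L_2>0$.
We show that it gives neither when $L_2/L_1$ is large.

Let $\sym$ be the space of symmetric traceless $3\times3$ matrices, with $|Q|^2=\tr(Q^2)$, and let $L=L_2/L_1\geq0$.
For $U\subset\R^3$ open, the non-dimensional energy at coexistence is
\begin{equation*}
E_L(Q;U)=\int_U e_L(Q)\,dx\,,\qquad e_L(Q)=\frac12|\nabla Q|^2+\frac L2|\dv Q|^2+f(Q)\,,
\end{equation*}
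where $(\dv Q)_i=\sum_j\partial_jQ_{ij}$ and
\begin{equation*}
f(Q)=\frac12|Q|^2-3\tr(Q^3)+\frac34|Q|^4\,.
\end{equation*}
Put $s(Q)=\sqrt{3/2}\,|Q|$. The inequality $\sqrt6\tr(Q^3)\leq|Q|^3$ gives
\begin{equation}\label{f-lower}
f(Q)\geq\tfrac13s(Q)^2\big(1-s(Q)\big)^2\,.
\end{equation}
The potential vanishes exactly at the isotropic state $0$ and on the nematic manifold $\N=\{n\otimes n-\frac13I:n\in\mathbb S^2\}$.
In these units, de Gennes' tension for $L>0$ is $\frac19\sqrt{1+L/6}$.
We write $Q_*=e_2\otimes e_2-\frac13I$ and $K_R=(-R/2,R/2)^3$.

Let $\A$ be the class of $Q\in H^1_{\mathrm{loc}}(\R^3;\sym)$ for which there are $P,T>0$ and $N\in\N$ such that $Q$ is $P$-periodic in $x_1$ and $x_2$, $Q=0$ for $x_3\leq-T$, and $Q=N$ for $x_3\geq T$.
We define the energy per unit area and the surface tension by
\begin{equation*}
\Eb(Q)=P^{-2}E_L\big(Q;(0,P)^2\times\R\big)\,,\qquad \sigma(L)=\inf_{Q\in\A}\Eb(Q)\,.
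\end{equation*}
The one-dimensional tension is
\begin{equation*}
\sigd(L)=\inf\int_\R\frac12|q'|^2+\frac L2|q'e_3|^2+f(q)\,dt\,,
\end{equation*}
where the infimum runs over all $q\in H^1_{\mathrm{loc}}(\R;\sym)$ with $q(t)\to0$ as $t\to-\infty$ and $\dist(q(t),\N)\to0$ as $t\to+\infty$.
Biaxial and oblique profiles are thus included.

We first check that $\sigma(L)$ is the tension seen in the sharp-interface limit.
For a bounded Lipschitz domain $\Om\subset\R^3$ and $Q\in H^1(\Om;\sym)$, let
\begin{equation*}
E_{\e,L}(Q)=\int_\Om\frac\e2\Big(|\nabla Q|^2+L|\dv Q|^2\Big)+\frac1\e f(Q)\,dx\,.
\end{equation*}

\begin{proposition}\label{prop:gamma}
Fix $L\geq0$ and let $\e\to0$.
If $E_{\e,L}(Q_\e)$ is bounded, then along a subsequence $s(Q_\e)\to\one_\D$ in $L^1(\Om)$ for a set $\D$ of finite perimeter in $\Om$.
For every set $\D$ of finite perimeter in $\Om$ and every family with $s(Q_\e)\to\one_\D$ in $L^1(\Om)$,
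\begin{equation*}
\liminf_{\e\to0}E_{\e,L}(Q_\e)\geq\sigma(L)\Per(\D;\Om)\,,
\end{equation*}
and there is such a family whose energy converges to the right-hand side.
\end{proposition}

The next two theorems give the size of $\sigma(L)$. The second is the main result.

\begin{theorem}[Lower Bound]\label{thm:lower}
There is $c>0$ such that, for all $L\geq0$,
\begin{equation*}
\sigma(L)\geq\frac19\qquad\text{and}\qquad\sigd(L)\geq c\sqrt{1+L}\,.
\end{equation*}
Moreover, if $Q\in\A$ and $\langle\cdot\rangle(t)$ denotes the average over the plane $\{x_3=t\}$, then
\begin{equation}\label{flux}
L\,\big|\langle Qe_3\rangle(t)-\langle Qe_3\rangle(t')\big|^2\leq2\,|t-t'|\,\Eb(Q)\qquad\text{for all }t,t'\in\R\,.
\end{equation}
\end{theorem}

\begin{theorem}[Upper Bound]\label{thm:upper}
There is an absolute constant $C$ such that
\begin{equation*}
\sigma(L)\leq C\qquad\text{for all }L\geq0\,.
\end{equation*}
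Moreover, there is a bounded Lipschitz map $Q^\infty:\R^3\to\sym$, independent of $L$ and of $x_2$, such that $\dv Q^\infty=0$, $Q^\infty=0$ for $x_3\leq0$, $\dist(Q^\infty,\N)\to0$ uniformly as $x_3\to\infty$, and $E_L(Q^\infty;K_R)\leq CR^2$ for all $R\geq1$.
\end{theorem}

With the elastic constants restored, the tension $\sqrt{L_1}\,\sigma(L_2/L_1)$ is therefore comparable to $\sqrt{L_1}$, however large $L_2$ is.
In particular, there is $L_*$ such that
\begin{equation}\label{gap}
\sigma(L)<\sigd(L)\qquad\text{for all }L>L_*\,,
\end{equation}
and $\sigma(L)/\sigd(L)\to0$ as $L\to\infty$.

The tension in the vector models of \cite{GNSV,LW} is also insensitive to the anisotropy, for a simpler reason: a vector field tangent to the interface can be switched off without creating divergence.
This is impossible for tensors, because
\begin{equation}\label{traction}
\Big|\Big(n\otimes n-\frac13I\Big)e_3\Big|^2=\frac19+\frac13n_3^2\geq\frac19\qquad\text{for every }n\in\mathbb S^2\,.
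\end{equation}

Our construction bears a resemblance to that of Bronsard, Louizos and Stantejsky \cite{BLS}, who treat a different problem, the boundary layer around a colloid with tangential anchoring in a magnetic field.
They estimate the energy from below along normal rays.
The boundary director that is optimal on each ray may force a line singularity which is too expensive.
They give up this director on a small set, and use the freedom to rotate it in a plane to trade the line for point defects.
A slow interpolation layer then connects their profile to the far field.

A similar trade occurs here, one dimension higher.
By \eqref{traction}, the tangential director forces a whole sheet of divergence along the interface, at a cost of order $\sqrt L$.
We give up this director in a layer that is invisible in the sharp-interface limit.
There we let it rotate in the plane $e_1^\perp$ as $x_1$ varies, which creates no divergence, in such a way that $Qe_3$ vanishes on average.
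The sheet is thereby traded for twist walls, which merge in pairs along lines as one moves into the nematic phase.
In contrast with \cite{BLS}, the divergence term couples different rays, and the resulting competitor beats every one-dimensional profile.

Period doubling is a classical device in the study of microstructure, see Kohn and M\"uller \cite{KM}.
The gain obtained by tilting the director along a bent stripe is analogous to the use of rotations by Chan and Conti \cite{CC}.
The additional point here is that the walls can be thickened as the pattern coarsens, so that the total cost is finite.
Optimal transition layers that are not one-dimensional are known in other models, such as the cross-tie wall of micromagnetics \cite{ARS}.

Our last result concerns one-dimensional symmetry.
We call $Q\in H^1_{\mathrm{loc}}(\R^3;\sym)$ an \emph{entire minimizer} if $E_L(Q;U)\leq E_L(Q+\varphi;U)$ for all bounded open $U$ and all $\varphi\in H^1_0(U;\sym)$.
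We say that it \emph{contains both phases} if each of the disjoint sets $\{|Q|<\frac14\}$ and $\{\dist(Q,\N)<\frac14\}$ has positive lower density in the balls $B_r(0)$ as $r\to\infty$.

\begin{theorem}\label{thm:entire}
Let $L>L_*$. There is an entire minimizer that contains both phases, and no such minimizer has the form $Q(x)=q(x\cdot\nu)$ with $\nu\in\mathbb S^2$.
\end{theorem}

We do not compute $\sigma(L)$ exactly, and we make no attempt to optimize $C$ or $L_*$.
Our results do not decide whether $\sigma(L)=\sigd(L)$ for small $L>0$.

\paragraph{Organization of the paper.}
Section~\ref{sec:exist} identifies $\sigma(L)$ as the surface tension.
Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}.
Section~\ref{sec:upper}, which can be read on its own, contains the construction behind Theorem~\ref{thm:upper}.
Entire minimizers are the subject of Section~\ref{sec:entire}.

\section{Existence of the Surface Tension}\label{sec:exist}

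Proposition~\ref{prop:gamma} follows the usual scheme for anisotropic singular perturbations \cite{BF,FM}.
We give the proof because one of the wells is a manifold and the director has no compactness.
As in \cite{GNSV}, only the modulus of the order parameter converges.
In this section, constants may depend on $L$.

We begin with three observations. First, let
\begin{equation*}
u(Q)=3t^2-2t^3\quad\text{with}\quad t=\min\{s(Q),1\}\,.
\end{equation*}
Since $|\nabla Q|^2\geq\frac23|\nabla s(Q)|^2$, inequality \eqref{f-lower} gives the Modica-Mortola bound
\begin{equation}\label{MM}
e_L(Q)\geq\tfrac23\,s\,|1-s|\,|\nabla s|\geq\tfrac19|\nabla u(Q)|\,,\qquad s=s(Q)\,.
\end{equation}

Second, if $|G|\leq2$, $0\leq\theta\leq1$ and $|\nabla\theta|\leq1$, then
\begin{equation}\label{glue}
e_L\big((1-\theta)Q+\theta G\big)\leq C\big(e_L(Q)+e_L(G)+|Q-G|^2\big)\,,\qquad|Q-G|^2\leq C\big(1+f(Q)\big)\,.
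\end{equation}
For the gradient terms this is immediate.
For the potential, use that $D^2f$ is bounded on $\{|Q|\leq2\}$ and that $f(Q)$ is comparable to $|Q|^4$ on $\{|Q|\geq2\}$.

Third, two points of $\N$ can be joined by a path $\gamma:[0,H]\to\N$ with $|\gamma'|\leq C/H$.
The layer $\gamma(x_3)$ has energy at most $C/H$ per unit area.
Together with mollification and the embedding $H^1_{\mathrm{loc}}\subset L^4_{\mathrm{loc}}$, this gives:
\begin{equation}\label{free}
\parbox{0.85\textwidth}{for every $\delta>0$ there is $T>0$ such that, for every $N\in\N$, some Lipschitz $Q\in\A$ has $Q=0$ for $x_3\leq-T$, $Q=N$ for $x_3\geq T$, and $\Eb(Q)\leq\sigma(L)+\delta$.}
\end{equation}

We will also use the simple transition $G_0(x)=\min\{1,\max\{x_3,0\}\}\,Q_*$.

\begin{lemma}\label{lem:cell}
Let $R_k\to\infty$ and let $Q_k\in H^1(K_{R_k};\sym)$ satisfy $\int_{K_{R_k}}|s(Q_k)-\one_{\{x_3>0\}}|\,dx=o(R_k^3)$. Then
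\begin{equation*}
\liminf_{k\to\infty}R_k^{-2}E_L(Q_k;K_{R_k})\geq\sigma(L)\,.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that the lower limit is a finite limit.
Fix $\alpha\in(0,\frac18)$ and an integer $\lambda\geq4$.
Decreasing $R_k$ by at most $\lambda$, we may assume that it is a multiple of $\lambda$.
We drop the index $k$ and put $\Pi=(-R/2,R/2)^2$.
Below, $C$ is independent of $\alpha,\lambda$, and $o(\cdot)$ refers to $k\to\infty$ with $\alpha,\lambda$ fixed.

\medskip
\noindent\underline{\textit{Choice of two slabs}}:
By averaging, there are slabs $\Sigma_\pm=\Pi\times(t_\pm,t_\pm+1)$ contained in $\{0<\pm x_3<\alpha R\}$ such that
\begin{equation*}
\int_{\Sigma_\pm}e_L(Q)+|s(Q)-\one_{\{x_3>0\}}|\,dx=o(R^2)\,.
\end{equation*}
We have $|Q|^2\leq C(f(Q)+s(Q))$.
By compactness and the growth of $f$, we also have $\dist^2(Q,\N)\leq\delta+C_\delta(f(Q)+|s(Q)-1|)$ for each $\delta>0$.
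Hence $\int_{\Sigma_-}|Q|^2$ and $\int_{\Sigma_+}\dist^2(Q,\N)$ are $o(R^2)$.

Divide $\Pi$ into squares $\Pi_j$ of side $\lambda$.
Let $\overline Q_j$ be the mean of $Q$ over $\Pi_j\times(t_+,t_++1)$, and let $N_j\in\N$ be a nearest point to $\overline Q_j$.
Since $|Q-N_j|\leq2|Q-\overline Q_j|+\dist(Q,\N)$, Poincar\'e's inequality gives
\begin{equation}\label{Nj}
\sum_j\int_{\Pi_j\times(t_+,t_++1)}|Q-N_j|^2\,dx=o(R^2)\,.
\end{equation}

\medskip
\noindent\underline{\textit{Top and bottom}}:
Put $H=\sqrt\lambda$.
Choose $\gamma_j:[t_+,\infty)\to\N$ with $|\gamma_j'|\leq C/H$, equal to $N_j$ up to $t_++1$ and to $Q_*$ from $t_++1+H$ on.
For $x'=(x_1,x_2)\in\Pi_j$ let $\zeta(x')=\min\{1,\dist(x',\partial\Pi_j)\}$, and set
\begin{equation*}
G(x)=\zeta(x')\gamma_j(x_3)+(1-\zeta(x'))Q_*\,.
\end{equation*}
This map is Lipschitz with $|\nabla G|\leq C$, and $\{\zeta<1\}$ has area at most $CR^2/\lambda$.
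Thus, using \eqref{Nj},
\begin{equation*}
E_L\big(G;\Pi\times(t_+,\infty)\big)+\int_{\Sigma_+}|Q-G|^2\,dx\leq CR^2\Big(\frac H\lambda+\frac1H\Big)+o(R^2)\,.
\end{equation*}
Let $\widetilde Q$ equal $0$ below $\Sigma_-$, $Q$ between the slabs and $G$ above $\Sigma_+$, with linear cut-offs in $x_3$ inside the slabs.
By \eqref{glue},
\begin{equation*}
E_L(\widetilde Q;\Pi\times\R)\leq E_L(Q;K_R)+C\lambda^{-1/2}R^2+o(R^2)\,.
\end{equation*}

\medskip
\noindent\underline{\textit{Lateral boundary}}:
For large $k$ we have $\widetilde Q=G_0$ on $\{|x_3|\geq2\alpha R\}$.
Among the frames $\{i<\dist(x',\partial\Pi)<i+1\}\times\R$ with $1\leq i\leq\alpha R-1$, there is one in which $\widetilde Q$ has energy $o(R^2)$.
We interpolate from $\widetilde Q$ to $G_0$ in this frame, and use $G_0$ between the frame and $\partial\Pi\times\R$.
By \eqref{glue}, this costs at most $C\alpha R^2+o(R^2)$.
The periodic extension of the new map belongs to $\A$, so
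\begin{equation*}
\sigma(L)\leq R^{-2}E_L(Q;K_R)+C(\alpha+\lambda^{-1/2})+o(1)\,.
\end{equation*}
Now let $k\to\infty$, and then $\alpha\to0$ and $\lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gamma}]
\underline{\textit{Compactness}}:
By the rescaled form of \eqref{MM}, $u(Q_\e)$ is bounded in $BV(\Om)$, so a subsequence converges in $L^1(\Om)$.
For each $\delta>0$ we have $|s-u|+u(1-u)\leq\delta+C_\delta f$ on $\sym$, and $\int_\Om f(Q_\e)\to0$.
The limit is therefore an indicator function $\one_\D\in BV(\Om)$, and $s(Q_\e)\to\one_\D$.

\medskip
\noindent\underline{\textit{Lower limit}}:
Pass to a subsequence realizing the lower limit, which we may assume finite, and along which the energy measures $\mu_\e$ converge weakly$^*$ to a measure $\mu$.
For $x_0$ in the reduced boundary $\partial^*\D\cap\Om$, let $O$ be a rotation taking $e_3$ to the inner normal $\nu$.
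Besicovitch's differentiation theorem holds for dilates of any bounded open convex neighbourhood of the origin, outside a null set that does not depend on the neighbourhood \cite[Proposition 2.2]{AD}.
Hence, for $\H^2$-a.e.\ $x_0$, the density of $\mu$ with respect to $\H^2$ on $\partial^*\D$ is
\begin{equation*}
\rho(x_0)=\lim_{r\to0}r^{-2}\mu(x_0+OK_r)\,.
\end{equation*}
Also, $\D$ blows up at $x_0$ to the half-space with inner normal $\nu$.
Choose $r_k\to0$ such that $\mu$ does not charge $\partial(x_0+OK_{r_k})$.
Then choose $\e_k$ so small that $R_k=r_k/\e_k\to\infty$, that $r_k^{-2}\mu_{\e_k}(x_0+OK_{r_k})\to\rho(x_0)$, and that the maps
\begin{equation*}
Q_k(y)=O^TQ_{\e_k}(x_0+\e_kOy)\,O
\end{equation*}
satisfy the hypothesis of Lemma~\ref{lem:cell}.
The energy is invariant under this action of rotations, so the lemma gives $\rho(x_0)\geq\sigma(L)$.
Integrating over $\partial^*\D\cap\Om$ proves the inequality.

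\medskip
\noindent\underline{\textit{Recovery sequence}}:
Every set of finite perimeter in $\Om$ can be approximated, in $L^1(\Om)$ and in perimeter, by polyhedral sets whose boundaries meet $\partial\Om$ in an $\H^2$-null set \cite[Lemma 3.1]{Baldo}.
By a diagonal argument we may assume that $\D\subset\R^3$ is such a set.
The map
\begin{equation*}
G_\e(x)=\min\{1,\dist(x,\R^3\setminus\D)/\e\}\,Q_*
\end{equation*}
has energy density at most $C/\e$, supported within distance $\e$ of $\partial\D$.

Given $\delta>0$, choose finitely many disjoint closed squares $\Pi_i\subset\Om$, each in the relative interior of a face, that cover $\partial\D\cap\Om$ up to area $\delta$.
Let $y_i\in\Pi_i$, and let $O_i$ be a rotation taking $e_3$ to the inner normal on $\Pi_i$.
Take $Q_i$ from \eqref{free} with $N=O_i^TQ_*O_i$ and a common $T\geq1$.
On the prism of height $2T\e$ centred on $\Pi_i$, replace $G_\e$ by
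\begin{equation*}
O_i\,Q_i\big(O_i^T(x-y_i)/\e\big)\,O_i^T\,.
\end{equation*}
For small $\e$ the prisms are disjoint and contained in $\Om$, and the two maps agree on their top and bottom.
We interpolate between them within distance $\e$ of the lateral faces, at a cost $O(\e)$.
The resulting maps satisfy $s(Q_\e)\to\one_\D$ and, by periodicity of $Q_i$,
\begin{equation*}
\limsup_{\e\to0}E_{\e,L}(Q_\e)\leq(\sigma(L)+\delta)\Per(\D;\Om)+C\delta\,.
\end{equation*}
A second diagonal argument, with $\delta\to0$, completes the proof.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

All three estimates come from integrating in the direction normal to the interface.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
If $Q\in\A$, then $u(Q)$ passes from $0$ to $1$ on almost every line parallel to $e_3$.
Integrating \eqref{MM} along these lines gives $\Eb(Q)\geq\frac19$.
In the same way, $\sigd(L)\geq\frac19$.

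Next let
\begin{equation*}
f_0=\min\big\{f(Q):\tfrac19\leq|Qe_3|\leq\tfrac29\big\}\,.
\end{equation*}
The minimum exists since $f$ is coercive, and it is positive by \eqref{traction}.
For any admissible profile $q$, \eqref{traction} also provides an interval $J$ on which $|qe_3|$ goes from $\frac19$ to $\frac29$ while staying between these values.
Therefore
\begin{equation*}
\int_J\frac L2|q'e_3|^2+f(q)\,dt\geq\sqrt{2f_0L}\int_J|q'e_3|\,dt\geq\frac{\sqrt{2f_0L}}9\,.
\end{equation*}
Together with $\sigd(L)\geq\frac19$, this gives $\sigd(L)\geq c\sqrt{1+L}$.

Finally, periodicity implies $\frac d{dt}\langle Qe_3\rangle=\langle\dv Q\rangle$ for $Q\in\A$.
The Cauchy-Schwarz inequality then yields \eqref{flux}.
\end{proof}

Inequality \eqref{flux} indicates what a competitor must look like.
Suppose that $Q=0$ on $\{x_3=t'\}$ and $Q=n\otimes n-\frac13I$ on $\{x_3=t\}$. Then
\begin{equation*}
\Big|\langle n_3^2\rangle(t)-\frac13\Big|\leq\Big(\frac{2|t-t'|\,\Eb(Q)}L\Big)^{1/2}\,.
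\end{equation*}
If the energy stays bounded as $L\to\infty$, then within distance $o(L)$ of the isotropic plane the director can be neither tangential nor normal: the mean of $n_3^2$ must be close to $\frac13$.
In particular, the full layer has thickness at least of order $L$.
The layers constructed in the next section have thickness $O(1+L)$.

\section{The Upper Bound}\label{sec:upper}

In this section $C$ denotes absolute constants.
All maps depend only on $(x,z)=(x_1,x_3)$, and subscripts $x,z$ denote derivatives.
If $Q$ is periodic in $x$ and $J$ is an interval, we write $\Eb(Q;J)=\int_J\fint e_L(Q)\,dx\,dz$, with the mean taken over a period.
We set $X\odot Y=X\otimes Y+Y\otimes X$ and
\begin{equation*}
n(\phi)=(0,\cos\phi,\sin\phi)\,,\qquad N(\phi)=n(\phi)\otimes n(\phi)-\tfrac13I\,.
\end{equation*}

Since $f$ is smooth and minimal on $\N$,
\begin{equation}\label{f-upper}
f(Q)\leq C\dist^2(Q,\N)
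\end{equation}
on any fixed bounded set.
Moreover, if $|n|=1$ and $Y\perp n$, comparison with the director $(n+Y)/|n+Y|$ shows that
\begin{equation}\label{tangent}
\dist\big(n\otimes n-\tfrac13I+n\odot Y,\ \N\big)\leq2|Y|^2\,.
\end{equation}

The construction has two ingredients.
Lemma~\ref{lem:complete} turns an angle $\phi(x,z)$ into a divergence-free tensor, by means of an Airy stress function and a stream function.
Proposition~\ref{prop:double} chooses the angle so as to double the period of a pattern of stripes at small cost.

\begin{lemma}\label{lem:complete}
Let $J$ be a compact interval. Let $\phi:\R\times J\to\R$ be even and $2\ell$-periodic in $x$, smooth on $[0,\ell]\times J$, and such that
\begin{equation}\label{third}
\int_0^\ell\sin^2\phi(x,z)\,dx=\frac\ell3\qquad\text{for all }z\in J\,.
\end{equation}
Put
\begin{gather*}
m(z)=\fint_0^\ell\sin\phi\cos\phi\,dx\,,\qquad a=\sin^2\phi-\frac13\,,\qquad b=\sin\phi\cos\phi-m\,,\\
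A=\int_0^xa\,,\qquad B=\int_0^xb\,,\qquad V=\int_0^xA\,.
\end{gather*}
Then
\begin{equation}\label{Qphi}
Q[\phi]=N(\phi)-m\,e_2\odot e_3-e_1\odot(0,B_z,A_z)+V_{zz}\,(e_1\otimes e_1-e_2\otimes e_2)
\end{equation}
is an $\sym$-valued Lipschitz map, $2\ell$-periodic in $x$, with $\dv Q[\phi]=0$.
\end{lemma}

\begin{proof}
The functions $a,b$ are even and $2\ell$-periodic with zero mean.
Hence $A,B$ are odd and periodic, and $V$ is even and periodic.
These functions and all their $z$-derivatives are Lipschitz.
In components,
\begin{equation}\label{matrix}
Q[\phi]=\begin{pmatrix}V_{zz}-\frac13&-B_z&-A_z\\-B_z&\frac13-a-V_{zz}&b\\-A_z&b&a\end{pmatrix}\,.
\end{equation}
The $x$-derivative of the first column is $(A_{zz},-b_z,-a_z)$, which is minus the $z$-derivative of the third column.
\end{proof}

We now define the stripes.
Fix a smooth nondecreasing $S:\R\to[0,\frac\pi2]$ with $S=0$ on $(-\infty,-1]$ and $S(t)+S(-t)=\frac\pi2$.
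Fix also a smooth $\theta:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$.
For $\ell\geq2^9$ let
\begin{equation}\label{scales}
w=\ell^{1/2}\,,\qquad h=\ell^{7/5}\,.
\end{equation}
Let $\phi_\ell$ be the $\ell$-periodic function with
\begin{equation*}
\phi_\ell(x)=S\Big(\frac{x-\ell/3}w\Big)-S\Big(\frac{x-2\ell/3}w\Big)\qquad\text{for }0\leq x\leq\ell\,.
\end{equation*}
It is even. It describes stripes of width $\ell/3$ with director $e_3$ in a background with director $e_2$, separated by twist walls of width $2w$.
It satisfies \eqref{third}, as shown in \eqref{mass} below. We put
\begin{equation*}
Q_\ell(x)=Q[\phi_\ell]=N(\phi_\ell)-m_\ell\,e_2\odot e_3\,,\qquad m_\ell=\fint_0^\ell\sin\phi_\ell\cos\phi_\ell\,dx\,.
\end{equation*}

\begin{proposition}\label{prop:double}
For every $\ell\geq2^9$ there is a divergence-free Lipschitz map $Q:\R\times[0,2h]\to\sym$, $2\ell$-periodic in $x$, such that
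\begin{gather*}
Q(x,0)=Q_\ell(x)\,,\qquad Q(x,2h)=Q_{2\ell}(x+\ell)\,,\\
|\nabla Q|\leq C\,,\qquad\dist(Q,\N)\leq C\ell^{-1/2}\,,\qquad\Eb\big(Q;(0,2h)\big)\leq C\ell^{-1/10}\,.
\end{gather*}
\end{proposition}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1]
\foreach \s in {1,-1}{
\fill[gray!35] (\s*1,0) .. controls (\s*1,1) and (\s*0.15,1) .. (\s*0.15,2)
.. controls (\s*0.15,2.8) and (0,2.8) .. (0,3.4) -- (0,4) -- (\s*1,4) -- (\s*1,3.4)
.. controls (\s*1,2.8) and (\s*1.15,2.8) .. (\s*1.15,2)
.. controls (\s*1.15,1) and (\s*2,1) .. (\s*2,0) -- cycle;}
\draw (-3,0) rectangle (3,4);
\draw[dashed] (-3,2) -- (3,2);
\node[below] at (-3,0) {$-\ell$};
\node[below] at (0,0) {$0$};
\node[below] at (3,0) {$\ell$};
\node[left] at (-3,2) {$h$};
\node[left] at (-3,4) {$2h$};
\node at (3.5,1) {$\Om_1$};
\node at (3.5,3) {$\Om_2$};
\end{tikzpicture}
\caption{One doubling step in the $(x,z)$-plane, not to scale. The director is close to $e_3$ in the shaded stripes and close to $e_2$ elsewhere.}
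\label{fig:double}
\end{figure}

\begin{proof}
We first introduce a family of angles satisfying \eqref{third}. Let
\begin{equation*}
g(t)=\int_{-t}^\infty\cos^2S(\tau)\,d\tau\,.
\end{equation*}
Then $0\leq g'\leq1$ and $g(t)=0$ for $t\leq-1$.
Since $\cos^2S(\tau)+\cos^2S(-\tau)=1$, we also have $g(t)=t$ for $t\geq1$.
It follows that $\max\{t,0\}\leq g(t)\leq\max\{t,1\}$.
For $0<v\leq\ell/12$ and $-v\leq p\leq\ell/3$ define
\begin{equation*}
r=\frac\ell3+v\,g\Big(\frac pv\Big)\,,\qquad\phi^{p,v}(x)=S\Big(\frac{x-p}v\Big)-S\Big(\frac{x-r}v\Big)\quad\text{for }0\leq x\leq\ell\,,
\end{equation*}
and extend $\phi^{p,v}$ to an even $2\ell$-periodic function.

We have $\ell/3+\max\{p,0\}\leq r\leq2\ell/3$.
So the two walls $(p-v,p+v)$ and $(r-v,r+v)$ are disjoint, and the second lies in $(0,\ell)$.
Consequently, for $0\leq x\leq\ell$,
\begin{equation*}
\sin^2\phi^{p,v}(x)=\cos^2S\Big(\frac{x-r}v\Big)-\cos^2S\Big(\frac{x-p}v\Big)\,.
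\end{equation*}
Both terms on the right vanish for $x\geq\ell$, so
\begin{equation}\label{mass}
\int_0^\ell\sin^2\phi^{p,v}\,dx=v\,g\Big(\frac rv\Big)-v\,g\Big(\frac pv\Big)=r-v\,g\Big(\frac pv\Big)=\frac\ell3\,.
\end{equation}
Let $\widetilde w=\sqrt{2\ell}$, which is at most $\ell/12$ because $\ell\geq2^9$. By definition,
\begin{equation}\label{ends}
\phi^{\ell/3,w}=\phi_\ell\qquad\text{and}\qquad\phi^{-\widetilde w,\widetilde w}=\phi_{2\ell}(\,\cdot+\ell)\,.
\end{equation}

We use two regions, see Figure~\ref{fig:double}.
In $\Om_1=[0,\ell]\times[0,h]$ the stripe is moved towards its mirror image. There we take
\begin{equation*}
v(z)=w\,,\qquad p(z)=\frac\ell3+\Big(w-\frac\ell3\Big)\theta\Big(\frac zh\Big)\,.
\end{equation*}
In $\Om_2=[0,\ell]\times[h,2h]$ the two inner walls annihilate and the outer walls thicken.
With $\vartheta=\theta(z/h-1)$, we take
\begin{equation*}
v(z)=w+(\widetilde w-w)\vartheta\,,\qquad p(z)=(1-2\vartheta)\,v(z)\,.
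\end{equation*}
Set $\phi(x,z)=\phi^{p(z),v(z)}(x)$ and $Q=Q[\phi]$.

The functions $p,v$ are smooth on $[0,2h]$ and constant near the endpoints.
By Lemma~\ref{lem:complete}, \eqref{mass} and \eqref{ends}, the map $Q$ is divergence-free and has the required traces.
By the parity of the entries in \eqref{matrix}, it suffices to estimate $Q$ for $0\leq x\leq\ell$.

Let $W=\{|x-p|<v\}\cup\{|x-r|<v\}$ be the wall region.
Its horizontal sections have length at most $Cw$, and $\phi\in\{0,\frac\pi2\}$ outside $W$. Thus
\begin{equation*}
|\phi_x|\leq Cw^{-1}\one_W\,,\qquad|m|\leq Cw/\ell\,.
\end{equation*}
Outside $W$ the director $n=n(\phi)$ is $e_2$ or $e_3$, so that
\begin{equation}\label{m-tangent}
-m\,e_2\odot e_3=n\odot Y_0\qquad\text{with }Y_0\perp n,\quad|Y_0|=|m|\,.
\end{equation}
Note also that, by \eqref{matrix}, every entry of $\nabla Q$ is a linear combination of
\begin{equation}\label{list}
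a_x,\quad b_x,\quad a_z,\quad b_z,\quad A_{zz},\quad B_{zz},\quad V_{zzz}\,.
\end{equation}

\bigskip
\noindent\underline{\textit{Energy in $\Om_1$}}:
Here $p\geq w$, so $r=p+\ell/3$ and the stripe is translated rigidly.
This means that $\phi_z=-p'\phi_x$, that $\phi=0$ at $x=0$ and $x=\ell$, and that $m$ is constant.
Integration in $x$ gives
\begin{equation}\label{AzBz}
A_z=-p'\sin^2\phi\,,\qquad B_z=-p'\sin\phi\cos\phi\,,\qquad V_{zz}=(p')^2\sin^2\phi-p''\int_0^x\sin^2\phi\,.
\end{equation}
In particular,
\begin{equation*}
-e_1\odot(0,B_z,A_z)=n\odot\big(p'\sin\phi\;e_1\big)\,.
\end{equation*}
The largest correction in \eqref{Qphi} is therefore tangent to $\N$, also inside the walls.
This is the main cancellation in the proof.

We have $|p^{(k)}|\leq C\ell/h^k$ for $k=1,2,3$, and hence $|V_{zz}|\leq C\ell^2/h^2$.
Apply \eqref{tangent} with $Y=p'\sin\phi\,e_1+Y_0$ outside $W$.
Inside $W$, apply it with $Y=p'\sin\phi\,e_1$ and treat the term $m\,e_2\odot e_3$ as an error. This gives
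\begin{equation}\label{dist1}
\dist(Q,\N)\leq C\Big(\frac{\ell^2}{h^2}+\frac{w^2}{\ell^2}+\frac w\ell\one_W\Big)\qquad\text{in }\Om_1\,.
\end{equation}

Differentiating \eqref{AzBz}, we find
\begin{gather*}
A_{zz}=-p''\sin^2\phi+(p')^2a_x\,,\qquad B_{zz}=-p''\sin\phi\cos\phi+(p')^2b_x\,,\\
V_{zzz}=3p'p''\sin^2\phi-(p')^3a_x-p'''\int_0^x\sin^2\phi\,.
\end{gather*}
Since $\ell\leq h$, these formulas and the identities $a_z=-p'a_x$, $b_z=-p'b_x$ bound all terms in \eqref{list}. We obtain
\begin{equation}\label{grad}
|\nabla Q|\leq C\Big(\frac1w\one_W+\frac1h\Big)\,.
\end{equation}

\bigskip
\noindent\underline{\textit{Energy in $\Om_2$}}:
Here $r=\ell/3+v\,g(1-2\vartheta)$, so the walls move only by a distance of order $w$.
For $k=1,2,3$, the $k$-th derivatives of $p,r,v$ are bounded by $Cw/h^k$.
Since $v\geq w$, the chain rule gives
\begin{equation*}
|\partial_z^k\phi|\leq Ch^{-k}\one_W\,,\qquad|m^{(k)}|\leq C\frac w{\ell h^k}\,.
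\end{equation*}
Therefore $|a_z|+|b_z|\leq C/h$ and, after integration in $x$,
\begin{equation*}
|\partial_z^kA|+|\partial_z^kB|\leq C\frac w{h^k}\,,\qquad|\partial_z^kV|\leq C\frac{w\ell}{h^k}\,.
\end{equation*}
As $w\leq\ell\leq h$, the bound \eqref{grad} holds in $\Om_2$ as well.
The last two terms in \eqref{Qphi} are bounded by $Cw/h$.
Using \eqref{tangent} and \eqref{m-tangent} outside $W$, we get
\begin{equation}\label{dist2}
\dist(Q,\N)\leq C\Big(\frac wh+\frac{w^2}{\ell^2}+\frac w\ell\one_W\Big)\qquad\text{in }\Om_2\,.
\end{equation}

\bigskip
\noindent\underline{\textit{Conclusion}}:
The pointwise bounds in the statement follow from \eqref{scales}, \eqref{dist1}, \eqref{grad} and \eqref{dist2}.
In particular $Q$ is bounded, so \eqref{f-upper} applies.
The walls occupy a fraction at most $Cw/\ell$ of each horizontal line, and $\dv Q=0$. Hence
\begin{align*}
\Eb\big(Q;(0,2h)\big)&\leq C\Big(\frac h{w\ell}+\frac1h+\frac{\ell^4}{h^3}+\frac{w^2}h+\frac{hw^3}{\ell^3}\Big)\\
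&=C\big(\ell^{-1/10}+\ell^{-7/5}+\ell^{-1/5}+\ell^{-2/5}+\ell^{-1/10}\big)\leq C\ell^{-1/10}\,.\qedhere
\end{align*}
\end{proof}

It remains to connect the finest stripes to the isotropic state and the coarsest ones to a constant director.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\ell_k=2^{9+k}$, $h_k=\ell_k^{7/5}$, $z_0=1$ and $z_{k+1}=z_k+2h_k$.

\bigskip
\noindent\underline{\textit{The first layer}}:
Let $a,b,A,B,V$ be the functions of $x$ that Lemma~\ref{lem:complete} associates with $\phi_{\ell_0}$.
Put $Q^\infty=0$ for $z\leq0$ and, for $0\leq z\leq1$,
\begin{equation*}
Q^\infty=\theta(z)\,Q_{\ell_0}-\theta'(z)\,e_1\odot(0,B,A)+\theta''(z)\,V\,(e_1\otimes e_1-e_2\otimes e_2)\,.
\end{equation*}
The first column is $(\theta''V-\theta/3,-\theta'B,-\theta'A)$ and the third is $(-\theta'A,\theta b,\theta a)$.
So $\dv Q^\infty=0$, and $\Eb(Q^\infty;(0,1))\leq C$ because $\ell_0$ is fixed.

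\bigskip
\noindent\underline{\textit{The branched layers}}:
On $[z_k,z_{k+1}]$ we use the map of Proposition~\ref{prop:double} with $\ell=\ell_k$, translated in $x$ so that the traces at $z=z_k$ agree.
This defines a bounded, Lipschitz, divergence-free map $Q^\infty$ on $\R^3$, and $\dist(Q^\infty,\N)\leq C\ell_k^{-1/2}$ in the $k$-th layer.
Below height $z_k$ it is $\ell_k$-periodic, and
\begin{equation}\label{sum}
\Eb\big(Q^\infty;(0,z_k)\big)\leq C+C\sum_{j=0}^\infty\ell_j^{-1/10}\leq C\,.
\end{equation}
If the $j$-th layer meets $K_R$, then its period satisfies $2\ell_j\leq Cz_j\leq CR$, so it contributes at most $CR^2\ell_j^{-1/10}$ to $E_L(Q^\infty;K_R)$.
Summing over $j$ gives $E_L(Q^\infty;K_R)\leq CR^2$ for $R\geq1$.

\bigskip
\noindent\underline{\textit{The last layer}}:
Given $L\geq0$, let $k$ be the smallest index with $h_k\geq L$, and write $\ell=\ell_k$, $h=h_k$, $w=\ell^{1/2}$.
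Up to a translation in $x$, the trace of $Q^\infty$ at $z=z_k$ is $Q_\ell$.
We keep $Q=Q^\infty$ for $z\leq z_k$. With $\tau=(z-z_k)/h$, we continue it by
\begin{equation*}
Q=\begin{cases}
N(\phi_\ell)-(1-\tau)\,m_\ell\,e_2\odot e_3&\text{for }0\leq\tau\leq1\,,\\
N\big((2-\tau)\phi_\ell\big)&\text{for }1\leq\tau\leq2\,,\\
Q_*&\text{for }\tau\geq2\,.
\end{cases}
\end{equation*}
Then $Q\in\A$. For $\tau\geq0$ the first column of $Q$ is the constant $-\frac13e_1$, so
\begin{equation*}
|\dv Q|=|Q_ze_3|\leq C/h\,.
\end{equation*}
Let $W$ be the wall region of $\phi_\ell$. Then \eqref{grad} holds for $\tau\geq0$.
For $\tau\geq1$ we have $Q\in\N$, while for $0\leq\tau\leq1$, \eqref{tangent} and \eqref{m-tangent} give
\begin{equation*}
\dist(Q,\N)\leq C\Big(\frac{w^2}{\ell^2}+\frac w\ell\one_W\Big)\,.
\end{equation*}
Therefore
\begin{equation*}
\Eb\big(Q;(z_k,\infty)\big)\leq C\Big(\frac h{w\ell}+\frac{hw^3}{\ell^3}+\frac{1+L}h\Big)\leq C\,.
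\end{equation*}
Adding \eqref{sum}, we conclude that $\sigma(L)\leq\Eb(Q)\leq C$.
The total thickness of the transition is $z_k+2h_k\leq C(1+L)$.
\end{proof}

\section{Analysis of Entire Minimizers}\label{sec:entire}

We now deduce Theorem~\ref{thm:entire} from \eqref{gap}.
Constants may again depend on $L$.
We first prove an energy bound that does not rely on a maximum principle.

\begin{lemma}\label{lem:growth}
Let $r\geq1$, and suppose that $Q$ minimizes $E_L(\cdot\,;B_{r+3})$ for its own boundary values. Then $E_L(Q;B_r)\leq Cr^2$.
\end{lemma}

\begin{proof}
Let $|y|\leq r+1$. Let $\zeta$ be a cut-off function supported in $B_2(y)$, with $\zeta=1$ on $B_1(y)$ and $|\nabla\zeta|\leq2$.
We test the Euler-Lagrange equation with $\zeta^4Q$ and use
\begin{equation*}
\tr\big(Df(Q)\,Q\big)=|Q|^2-9\tr(Q^3)+3|Q|^4\geq|Q|^4-C\,.
\end{equation*}
With Young's inequality, this gives
\begin{equation*}
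\int\zeta^4\big(|\nabla Q|^2+|Q|^4\big)\leq C+C\int\zeta^3|Q||\nabla Q|\leq C+\frac12\int\zeta^4\big(|\nabla Q|^2+|Q|^4\big)\,.
\end{equation*}
Thus $E_L(Q;B_1(y))\leq C$, and by covering, $E_L(Q;B_{r+1}\setminus B_r)\leq Cr^2$.
Now compare $Q$ with $(1-\theta)Q$, where $\theta=1$ on $B_r$, $\theta=0$ outside $B_{r+1}$ and $|\nabla\theta|\leq1$.
The claim follows from \eqref{glue} with $G=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entire}]
\underline{\textit{No one-dimensional minimizer}}:
Suppose that an entire minimizer containing both phases depends on one variable.
After a rotation, $Q(x)=q(x_3)$.
By Lemma~\ref{lem:growth}, $q$ has finite one-dimensional energy.
Hence $q$ is uniformly continuous, and at each end of $\R$ it approaches either $0$ or $\N$.
Both phases are present, so after another rotation $q$ is admissible for $\sigd(L)$.

Let $\delta=\frac14(\sigd(L)-\sigma(L))>0$.
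For $T$ large, the energy of $q$ on $(-T,T)$ is at least $\sigd(L)-\delta$.
Let $N\in\N$ be a nearest point to $q(T)$.
By \eqref{free}, for $T$ large there is a Lipschitz $\widehat Q\in\A$ with $\Eb(\widehat Q)\leq\sigma(L)+\delta$, equal to $0$ for $x_3\leq-T+1$ and to $N$ for $x_3\geq T-1$.
We join it linearly to $q(-T)$ and $q(T)$ in the two remaining unit slabs.
For $T$ large, this costs at most $\delta$ per unit area.

Fix such a $T$. In the box $(-R,R)^2\times(-T,T)$, interpolate between this map and $q(x_3)$ within distance $1$ of the lateral faces, at a cost $O(R)$.
Minimality of $Q$ gives
\begin{equation*}
4R^2\big(\sigd(L)-\delta\big)\leq4R^2\big(\sigma(L)+2\delta\big)+O(R)\,,
\end{equation*}
which is false for large $R$.

\bigskip
\noindent\underline{\textit{Existence}}:
Let $R=2^k$, and let $M$ be an integer to be fixed.
By the direct method, there is a minimizer $Q_k$ of $E_L$ in $Z=(-R,R)^2\times(-MR,MR)$ with boundary values $G_0$.
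Comparison with $G_0$ shows that its energy is at most $C_0R^2$, with $C_0$ independent of $M$.

The function $u_k=u(Q_k)$ equals $1$ on $\partial Z\cap\{x_3>1\}$ and $0$ on $\partial Z\cap\{x_3<0\}$.
Integrating \eqref{MM} along rays parallel to $e_1$ gives
\begin{equation*}
\int_{Z\cap\{x_3>1\}}(1-u_k)\,dx+\int_{Z\cap\{x_3<0\}}u_k\,dx\leq18\,C_0R^3\,.
\end{equation*}
Fix $M>36C_0+2$. Then the mean of $u_k$ exceeds $\frac12$ on one of the cubes $K_R+(j+\frac12)Re_3$, $1\leq j\leq M-2$, and is less than $\frac12$ on one of their mirror images in $\{x_3<0\}$.
Sliding one cube to the other, we find a cube $K^{k,k}$ of side $2^k$ on which the mean is exactly $\frac12$.
Its distance from $\partial Z$ is at least $R/2$.

If the mean on a cube is $\frac12$, then it is at least $\frac12$ on one of its eight dyadic children and at most $\frac12$ on another.
Sliding again produces a subcube of half the side with mean $\frac12$.
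We thus obtain cubes $K^{k,0}\subset\dots\subset K^{k,k}$, where $K^{k,j}$ has side $2^j$ and $u_k$ has mean $\frac12$ on each.
Translate so that $K^{k,0}$ is centred at the origin. Then $Q_k$ is minimizing in $B_{R/2}$.

By Lemma~\ref{lem:growth}, a subsequence of $(Q_k)$ converges to some $Q$, weakly in $H^1_{\mathrm{loc}}$ and strongly in $L^4_{\mathrm{loc}}$.
For fixed $U$ and $\varphi\in H^1_0(U;\sym)$, the difference $E_L(Q_k+\varphi;U)-E_L(Q_k;U)$ is nonnegative for large $k$.
It is affine in $\nabla Q_k$ and cubic in $Q_k$, so it passes to the limit.
Hence $Q$ is an entire minimizer.

Along a further subsequence, $K^{k,j}$ converges for each $j$ to a cube $K^j\ni0$ of side $2^j$, on which $u(Q)$ has mean $\frac12$.
By Lemma~\ref{lem:growth}, the mean of $f(Q)$ on $K^j$ tends to $0$ as $j\to\infty$.
Since $u(0)=0$ and $u=1$ on $\N$, each of the sets $\{|Q|<\frac14\}$ and $\{\dist(Q,\N)<\frac14\}$ fills a proportion of $K^j$ that tends to $\frac12$.
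As $K^j\subset B_{2^{j+1}}$, the minimizer $Q$ contains both phases.
\end{proof}

\end{document}
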